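\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Analysis of the LLL Algorithm in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The LLL algorithm extends Euclid's algorithm to lattices. Its precise average-case behaviour has been known only in dimension two. We analyse it in every fixed dimension, on the standard random modular bases, without any heuristic assumption. The number of swaps is asymptotically Gaussian, with mean and variance proportional to the size of the input. For prime moduli the output basis also has a limit law, which is the invariant measure on one particular fundamental domain. As in the analysis of the Continued Logarithm Algorithm by Rotondo, Vall\'ee and Viola, we keep track of an extra component which records the history of the execution. The extended system lies above a diagonal flow on the space of lattices. We prove that the algorithm forgets its whole past each time this flow visits a certain open set.
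\end{abstract}

\section{Introduction}

In 1982, Lenstra, Lenstra and Lov\'asz \cite{LLL} gave a polynomial-time algorithm which turns any basis of a lattice into a basis of short vectors. It alternates integer translations, which play the role of divisions, with swaps. On the basis $(q,0),(p,1)$, it essentially performs the first half of the centred Euclid algorithm on the pair $(p,q)$.

\smallskip
The algorithm depends on a parameter $\delta\in(1/4,1)$. For the inputs considered here, of dimension $d$ and determinant $N$, the worst-case analysis bounds the number $K$ of swaps and the first output vector $b_1$ by
\begin{equation}\label{worst}
K\le \frac{2(d-1)\log N}{\log (1/\delta)},\qquad \|b_1\|\le (\delta-1/4)^{-(d-1)/4}N^{1/d}.
\end{equation}

For gcd algorithms, much more than such bounds is known. The number of steps of Euclid's algorithm is asymptotically Gaussian \cite{He,BV}. Dynamical analysis has also reached algorithms with shifts, such as the Binary algorithm \cite{Va,Mo} and the Continued Logarithm Algorithm \cite{RVV}, as well as the Brun and Jacobi--Perron maps \cite{BCLP}. A long-standing aim of this programme is to reach lattice reduction \cite{VV}. This has been done in dimension two \cite{DFV,VV}. For $d\ge3$, there are upper bounds on the mean cost \cite{DV}, and analyses of sandpile models that imitate the algorithm \cite{MV,DKTWY}. The output is mainly known through experiments. For $\delta$ near $1$, they give $\|b_1\|\approx1.02^dN^{1/d}$ on several kinds of inputs \cite{NS}, although most reduced bases are close to the worst case \cite{KV}. To our knowledge, no asymptotic equivalent of the mean cost, and no limit law for the cost or for the output, has been proved for any $d\ge3$.

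\smallskip
We obtain all three in every fixed dimension. The inputs are the random bases defined by $m$ congruences modulo $q$, so that $N=q^m$. As $q\to\infty$, we prove that $K$ is \emph{asymptotically Gaussian}, with
$$\E[K]\sim\Big(\sum_{k=m}^{d-1}\frac{\kappa_k}{k}\Big)\log N,\qquad
{\rm Var}[K]\sim\Big(\sum_{k=m}^{d-1}\frac{\sigma_k^2}{k}\Big)\log N .$$
The constants $\kappa_k,\sigma_k$ are positive and depend only on $k$ and $\delta$ (Theorem~\ref{cost}). For prime $q$, we also prove that the normalized \emph{output basis has a limit law}, which does not depend on $m$ (Theorem~\ref{output}). Among all the reduced bases of a typical lattice, the algorithm selects a distinguished one, and we identify it.

\smallskip
The usual method studies the transfer operator of an expanding map. It does not apply directly here. When the algorithm inserts a new vector into a reduced basis of rank $k$, it essentially handles $k+1$ vectors of $\R^k$. It acts in an expanding way on the linear relation between them. However, its decisions also depend on the Euclidean structure of $\R^k$, on which it acts with neither expansion nor contraction.

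\smallskip
Our starting point is the idea of Rotondo, Vall\'ee and Viola \cite{RVV}: when the natural system of an algorithm is not sufficient, add a component which records the history without steering the execution. Their extra component is dyadic. Ours is the $(k+1)$-th coordinate of the vectors, which the algorithm hardly sees until the insertion is nearly over. With this coordinate, the vectors generate a lattice, and we show that the algorithm follows its orbit under a diagonal flow. The orbit does not determine the current basis a priori, since a lattice has many reduced bases. The central result is that there is an open set of lattices where \emph{all executions merge}. The cost then becomes an additive observable of the flow, and the output is obtained by coupling from the past, in the sense of Propp and Wilson \cite{PW}.

\smallskip
Reduction along a one-parameter family of norms goes back to Hermite; see Lagarias \cite{La}. Central limit theorems along expanding horospheres were proved, for Diophantine counting functions, in \cite{DFVi,BG}. Our probabilistic step adapts the cumulant method of Bj\"orklund and Gorodnik \cite{BG}.

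\paragraph{\bf\em Plan of the paper and notation.}
Section 2 describes the algorithm and splits it into stages. Section 3, which is deterministic apart from one volume estimate, proves the merging property. Section 4 derives the limit laws.

The parameters $d,m,\delta$ are fixed. Implied constants, and the positive constants $c,C$, may depend on them and on any displayed subscript. We write $X_n={\rm SL}_n(\R)/{\rm SL}_n(\Z)$ for the space of lattices of covolume $1$ in $\R^n$, and $\nu$ for its invariant probability. The distance on $X_n$ comes from a right-invariant Riemannian metric on ${\rm SL}_n(\R)$. For a function $\phi$ on $X_n$, we let $\|\phi\|$ be the sum of its sup norm and its Lipschitz constant. The height $\hgt(x)$ of a lattice is the maximum of $1$ and the inverse of the length of its shortest nonzero vector.

\section{The LLL algorithm and its stages.}

We recall the algorithm, define the probabilistic model, and associate an orbit in a space of lattices with each stage of the execution.

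\paragraph{\bf\em Description of the algorithm.}
Let $b_1,\dots,b_d$ be a basis of a lattice $L$. Its Gram--Schmidt decomposition is $b_i=b_i^*+\sum_{j<i}\mu_{ij}b_j^*$, and we let $\ell_i=\|b_i^*\|$. Its \emph{flag} $F$ is the sequence of sublattices $F_i=\Z b_1+\dots+\Z b_i$, of covolumes $\vol F_i=\ell_1\cdots\ell_i$. Size-reduction achieves $|\mu_{ij}|\le1/2$ without changing the flag. A size-reduced basis, or its flag, is \emph{reduced} if
\begin{equation}\label{lovasz}
\ell_{i+1}^2+\mu_{i+1,i}^2\,\ell_i^2\ge\delta\,\ell_i^2\qquad(1\le i<d).
\end{equation}
The algorithm size-reduces the basis, swaps $b_i$ and $b_{i+1}$ for the least $i$ which violates \eqref{lovasz}, and repeats until the basis is reduced. This is the order of swaps of \cite{LLL}. Ties in the size-reduction of $b_i$ may be broken by any deterministic rule that only looks at $b_1,\dots,b_i$.

We use five elementary facts, valid in every dimension.
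\begin{itemize}
\item[(L1)] If all $|\mu_{ij}|<1/2$, the size-reduced basis is determined by its flag, up to signs. The next flag is then determined too.
\item[(L2)] A swap at $i$ only changes $F_i$, and multiplies its covolume by less than $\sqrt\delta$. So the potential $\Pi(F)=\sum_{i<d}\log\vol F_i$ drops by more than $\frac12\log(1/\delta)$. The new lengths $\ell_i,\ell_{i+1}$ are at most the old $\ell_i$.
\item[(L3)] A reduced flag satisfies $\ell_i\ll\ell_j$ for $i\le j$.
\item[(L4)] Every primitive sublattice $P$ of rank $d-1$ satisfies $\vol P\ge\vol L/\max_i\ell_i$. If $P\ne F_{d-1}$, the maximum may be restricted to $i<d$.
\item[(L5)] There is a constant $M_0$ such that a flag with $\ell_{i+1}\ge M_0\ell_i$ for all $i$ is the only reduced flag of its lattice.
\end{itemize}
For (L4), write $P=\ker\eta$ with $\eta:L\to\Z$ onto, so that $\vol P=\|\eta\|\vol L$. If $i$ is the least index with $\eta(b_i)\ne0$, then $|\eta(b_i^*)|\ge1$ and $\|\eta\|\ge1/\ell_i$. For (L5), the flag is clearly reduced, and every lattice vector outside $F_1$ has length at least $\min_{i\ge2}\ell_i\ge M_0\ell_1$. The first vector of any reduced basis is within a constant factor of the shortest one, so it generates $F_1$. Project orthogonally to $F_1$ and use induction.

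\paragraph{\bf\em Probabilistic model.}
Fix $1\le m<d$. For an integer $q\ge2$, the input is
\begin{equation}\label{model}
b_i=q\,e_i\quad(i\le m),\qquad b_i=\xi_i+e_i\quad(m<i\le d),
\end{equation}
where the $\xi_i$ are independent and uniform in $\{0,\dots,q-1\}^m\times\{0\}^{d-m}$. The determinant is $N=q^m$. These are the $q$-ary bases of lattice cryptography. The case $m=1$ is the model of Goldstein and Mayer \cite{GM}, used in the experiments of \cite{NS}.

Let $L_k\subset\Z^k$ be generated by the first $k$ input vectors. For $m\le k<d$, \emph{stage} $k$ begins when $b_1,\dots,b_k$ are reduced for the first time, and ends when $b_1,\dots,b_{k+1}$ are. It is an execution of the algorithm on $L_{k+1}$, which starts from a flag with $F_k=L_k$. Its number of swaps $K_k$ depends only on $\xi_{m+1},\dots,\xi_{k+1}$, and $K=\sum_k K_k$.

\paragraph{\bf\em Dynamical system.}
Fix $k$, and let $n=k+1$ and $X=X_n$. Write the vectors of $\R^n$ as $w=(z,y)\in\R^k\times\R$. For $t\in\R$ and $v\in\R^k$, set
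$$\|w\|_t^2=|z|^2+e^{-2t}y^2,\qquad a_tw=e^{t/n}(z,e^{-t}y),\qquad u(v)w=(z+yv,y).$$
The maps $a_t$ and $u(v)$ belong to ${\rm SL}_n(\R)$, and
\begin{equation}\label{comm}
a_t\,u(v)=u(e^tv)\,a_t,\qquad \|a_tw\|_{T-t}=e^{t/n}\|w\|_T .
\end{equation}

\begin{proposition}\label{stage}
$(a)$ Let $m\le k<d$, $T=\frac1k\log N$ and $\Lambda=e^{-T}L_k\in X_k$. Up to a similarity, stage $k$ is an execution of the algorithm, for the norm $\|\cdot\|_T$, on the lattice
$$x=u(v)(\Lambda\oplus\Z),\qquad\hbox{which satisfies}\quad a_Tx=N^{-1/n}L_n .$$
Given $\xi_{m+1},\dots,\xi_k$, the vector $v$ is uniform in $e^{-T}\Z^k/\Lambda$.

$(b)$ For $m\le k\le d$ and $R\ge1$, one has $\PP[\hgt(N^{-1/k}L_k)>R]\ll R^{-k}\sum_{r\mid q}1/r$.
\end{proposition}

\begin{proof}
$(a)$ Apply $(z,y)\mapsto(e^{-T}z,y)$ to $L_n$, and let $v=e^{-T}\xi_n$. The values of $\xi_n$ form a system of representatives of $\Z^k/L_k$.

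$(b)$ For $k=m$, the normalized lattice is $\Z^m$. Let $k>m$. A vector $z\in\Z^k$ belongs to $L_k$ if and only if $(z_1,\dots,z_m)\equiv\sum_{i>m}z_i\xi_i\pmod q$. With $r=\gcd(q,z_{m+1},\dots,z_k)$, this event has probability $r^m/N$ if $z\in r\Z^k$, and $0$ otherwise. There are $O(N(rR)^{-k})$ nonzero points of $r\Z^k$ of length less than $N^{1/k}/R$. Sum over $r\mid q$. \qed
\end{proof}

\section{The extended dynamical system.}

For large $T$, the norm $\|\cdot\|_T$ nearly ignores the coordinate $y$. We now follow this coordinate during the execution, and compare the successive flags with the orbit $(a_tx)_{t\le T}$.

\paragraph{\bf\em Checkpoints and dates.}
Let $x\in X$ and $T\in\R$ be arbitrary. A \emph{run} on $(x,T)$ is an execution on $x$ for the norm $\|\cdot\|_T$, with ties broken in any way. The lengths $\ell_i$ and the potential $\Pi$ refer to this norm. We write $\ell_i(t)$ and $\vol_t$ for the norm $\|\cdot\|_t$, so that $\vol_tx=e^{-t}$.

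A \emph{checkpoint} is a flag of $x$ whose part $F_1,\dots,F_k$ is reduced. A run goes from one checkpoint to the next by a \emph{round}: one swap at $k$, followed by swaps at smaller indices. With a checkpoint we associate
$$V=\ell_1\cdots\ell_k,\qquad\lambda=\max_{i\le k}\ell_i,\qquad\tau=-\log(\lambda V),\qquad
\omega=\sup_{0\ne w\in\R F_k}\frac{|y|}{\|w\|_T}.$$
We call $\tau$ its \emph{date} and $\omega$ its \emph{slope}. A round has the date of its initial checkpoint. A checkpoint is \emph{admissible} if $\omega\le e^\tau$, and a run is admissible if it starts from such a checkpoint.

The run of Proposition \ref{stage} is admissible and starts at a date $\tau\le0$, since initially $\omega=0$ and $V=1\le\lambda$. By \eqref{comm}, the map $a_t$ sends admissible runs on $(x,T)$ to admissible runs on $(a_tx,T-t)$, and subtracts $t$ from all dates.

\begin{proposition}\label{shadow}
Let $F^0,F^1,\dots$ be the checkpoints of an admissible run on $(x,T)$, with parameters $V_j,\lambda_j,\tau_j,\omega_j$.

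$(a)$ The dates increase, and the last one is at least $T-C_0$, for a constant $C_0\ge0$.

$(b)$ For $j\ge1$, one has $\omega_j\ll1/(\lambda_{j-1}V_j)\le e^{\tau_j}$.

$(c)$ If $\tau_{j-1}\le t\le\tau_j$ and $t\le T$, then $\vol_tF^j_k\ll\vol_tP$ for every primitive sublattice $P$ of rank $k$.
\end{proposition}

\begin{proof}
$(a)$ By (L2), $V_j\le\sqrt\delta\,V_{j-1}$ and $\lambda_j\le\lambda_{j-1}$. The last checkpoint is reduced, so it satisfies $e^{-T}/V=\ell_n\gg\lambda$.

$(b)$ The linear form $e^{-T}y$ has norm $1$ for $\|\cdot\|_T$. Hence $e^{-T}\omega$ is the sine of the angle between the hyperplanes $\R F_k$ and $\{y=0\}$. Let $\ell_k,\ell_n$ be the lengths at $F^{j-1}$, and $\ell_k'$ the $k$-th length just after the next swap. This swap turns the hyperplane by an angle whose sine is
$$\frac{\ell_n}{\ell'_k}=\frac{e^{-T}}{V_{j-1}\ell'_k}=\frac{e^{-T}}{V_j\,\ell_k}\ll\frac{e^{-T}}{V_j\,\lambda_{j-1}},$$
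where we used (L3). The rest of the round does not move the hyperplane. Sines of angles satisfy the triangle inequality, so
$$\omega_j\le\frac1{\lambda_0V_0}+\sum_{i=1}^j\frac C{\lambda_{i-1}V_i}\ll\frac1{\lambda_{j-1}V_j}\sum_{i=0}^j\delta^{(j-i)/2}.$$

$(c)$ For $t\le T$, the form $\|\cdot\|_t^2$ is $\|\cdot\|_T^2$ plus the rank-one form $(e^{-2t}-e^{-2T})y^2$. Therefore every checkpoint satisfies, for $i\le k$,
\begin{equation}\label{compare}
V\le\vol_tF_k\le(1+e^{-t}\omega)V,\qquad \ell_i(t)\le(1+e^{-t}\omega)\lambda,\qquad \ell_n(t)\le e^{-t}/V.
\end{equation}
Let $W=e^{-t}/\lambda_{j-1}$. By $(b)$ and \eqref{compare}, we have $\vol_tF_k^j\ll V_j+W$.

Since $t\ge\tau_{j-1}$, we have $\omega_{j-1}\ll e^t$ and $e^{-t}/V_{j-1}\le\lambda_{j-1}$. So all the lengths $\ell_i(t)$ of $F^{j-1}$ are $O(\lambda_{j-1})$, and (L4) gives $\vol_tP\gg W$. This concludes the proof when $V_j\le W$.

If $V_j>W$, then $(b)$ gives $\omega_j\ll e^t$, and $t\le\tau_j$ gives $\lambda_j\le e^{-t}/V_j$. So all the lengths $\ell_i(t)$ of $F^j$ are $O(e^{-t}/V_j)$, and (L4) gives $\vol_tP\gg V_j$. \qed
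\end{proof}

\paragraph{\bf\em Where the runs merge.}
Fix $M\ge4$ so that $M/2$ exceeds the constant $M_0$ of (L5), in dimensions $k$ and $n$, and the implied constant of Proposition \ref{shadow}$(c)$. Let $x_*\in X$ be the lattice with basis $M^{i-(n+1)/2}e_i$, $1\le i\le n$. With $g\in{\rm SL}_n(\R)$ and the operator norm, define the open sets
$$\cO=\{gx_*:\|g-I\|<1/10\},\qquad\cO'=\{gx_*:\|g-I\|<1/20\}.$$
If $a_tx=gx_*\in\cO$, let $G(x,t)$ be the image under $a_{-t}g$ of the coordinate flag of $x_*$. It satisfies $\ell_{i+1}(t)\ge0.8M\ell_i(t)$. By (L5), it is the only reduced flag of $x$ for $\|\cdot\|_t$, and so does not depend on the choice of $g$.

\begin{proposition}\label{merge}
Assume $a_tx\in\cO$ and $t\le T-C_0$, and let $G=G(x,t)$.

$(a)$ The flag $G$ is an admissible checkpoint. Its date lies in $(t,t+C_1]$, for a constant $C_1$. It satisfies $\ell_i\asymp e^{-t/n}$ for $i\le k$, and $\Pi(G)=-kt/2+O(1)$.

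$(b)$ In every admissible run on $(x,T)$ which starts at a date less than $t$, the first checkpoint of date at least $t$ is $G$.

$(c)$ Such a run performs $O(T-t+1)$ swaps after $G$.
\end{proposition}

\begin{proof}
$(a)$ On $\R G_k$, we have $e^{-t}|y|\le|z|$. Hence $\omega\le e^t$, and $\ell_i\le\ell_i(t)\le\sqrt2\,\ell_i$ for $i\le k$. It follows that $\ell_{i+1}\ge(M/2)\ell_i$ for $i<k$, so $G$ is a checkpoint. Moreover $\ell_i(t)\asymp e^{-t/n}$, and $\lambda V\le e^{-t}\ell_k(t)/\ell_n(t)<e^{-t}$. All the claims follow.

$(b)$ This checkpoint $F^j$ exists by Proposition \ref{shadow}$(a)$, and $j\ge1$. If $F^j_k\ne G_k$, then (L4) applied to $G$ gives $\vol_tF^j_k\ge(M/2)\vol_tG_k$, which contradicts Proposition~\ref{shadow}$(c)$. So $F^j_k=G_k$. Now (L5), applied to the lattice $G_k$ with the norm $\|\cdot\|_T$, gives $F^j=G$.

$(c)$ Every nonzero $w\in x$ satisfies $\|w\|_T\ge e^{t-T}\|w\|_t\gg e^{t-T}e^{-t/n}$. By Minkowski's theorem, every flag has potential at least $-kt/2-O(T-t+1)$. Conclude with $(a)$ and (L2). \qed
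\end{proof}

\paragraph{\bf\em The cost as a function on $X$.}
Fix $h>0$; constants in this paragraph may depend on it. We count the swaps in the rounds dated in $[0,h)$. View a basis as a matrix $B\in{\rm SL}_n(\R)$, after changing one sign if needed. The decisions of the algorithm, and the condition $0\le\tau<h$, are governed by the signs of
$$\mu_{ij}\pm\tfrac12,\qquad\ell_{i+1}^2+(\mu_{i+1,i}^2-\delta)\ell_i^2,\qquad\ell_i^2V^2-1,\qquad\ell_i^2V^2-e^{-2h},$$
with $j<i\le n$ in the first expression and $i\le k$ in the others. Their denominators are products of Gram determinants of $F_1,\dots,F_k$, which are positive. Clearing them gives finitely many \emph{test polynomials} $\Theta(B,\varepsilon)$, where $\varepsilon=e^{-2T}$.

Each $\Theta(B,0)$ is a polynomial in the matrix $Z$ formed by the first $k$ rows of $B$. It is not the zero polynomial: at $\varepsilon=0$ we have $\ell_n=0$, whereas $\ell_1,\dots,\ell_k>0$ and the $\mu_{ij}$ take arbitrary values. The Haar measure on $\{\|B\|\le R\}$ projects to a measure with density $O(R^n)$ in $Z$. The standard sublevel estimate for polynomials (the Remez inequality) then bounds the Haar measure of $\{\|B\|\le R,\ |\Theta(B,0)|<\eta\}$ by $O(R^C\eta^c)$. So, for a large constant $D$, the following condition fails on a set of $\nu$-measure $O(e^{-s})$:
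\begin{itemize}
\item[$(i)$] every basis $B$ of $x$ with $\|B\|\le e^{3s}$ satisfies $|\Theta(B,0)|\ge e^{-Ds}$ for all $\Theta$.
\end{itemize}
Let $X^*$ be the set of $x$ such that $a_tx\in\cO$ for arbitrarily large negative $t$. It has full measure, as the flow is ergodic. Let $\cR_s$ be the set of $x\in X^*$ which satisfy $(i)$ and
\begin{itemize}
\item[$(ii)$] $a_\alpha x$ and $a_\beta x$ belong to $\cO'$ for some integers $\alpha\in[-s,-s/2]$ and $\beta\in[s/2,s]$.
\end{itemize}

\begin{proposition}\label{stable}
There are constants $s_0,D'$ such that, for $s\ge s_0$ and $x\in\cR_s$, there is an integer $f_h(x)=O(s)$ with the following property. If $\dist(x,x')\le e^{-D's}$ and $T\ge D's$, then every admissible run on $(x',T)$ which starts at a date less than $-s$ performs exactly $f_h(x)$ swaps in its rounds dated in $[0,h)$. The integer $f_h(x)$ does not depend on $s$.
\end{proposition}

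\begin{proof}
Consider a run on $(x,T_0)$, with $T_0=D's$, which starts from $G(x,\alpha)$. By Proposition \ref{merge}, it reaches $G(x,\beta)$. We call this part the reference path. It has $O(s)$ swaps, since the two potentials differ by $O(s)$.

We first bound its size-reduced bases. Along the path, (L2) and Propositions \ref{shadow}$(b)$ and \ref{merge}$(a)$ show that $\max_{i\le k}\ell_i$, the slope $\omega$ and $1/V$ are all $O(e^s)$. The vectors $b_1,\dots,b_k$ and $b_n-b_n^*$ lie in $\R F_k$ and have norm $O(e^s)$, so their coordinates are $O(e^{2s})$. The vector $b_n^*$ has norm $e^{-T_0}/V$, so its coordinates are at most $1/V$. Hence $\|B\|\le e^{3s}$ for large $s$, and $(i)$ applies to all these bases.

Write $x'=gx$ with $\|g-I\|\ll e^{-D's}$. For these bases and all $T\ge D's$,
$$|\Theta(gB,e^{-2T})-\Theta(B,0)|\ll e^{Cs-D's}.$$
For large $D'$, the number $\Theta(gB,e^{-2T})$ is therefore nonzero, and has the sign of $\Theta(B,e^{-2T_0})$. Moreover $a_\alpha x'$ and $a_\beta x'$ lie in $\cO$, with $G(x',\alpha)=gG(x,\alpha)$ and $G(x',\beta)=gG(x,\beta)$.

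A run on $(x',T)$ as in the statement passes through $G(x',\alpha)$, by Proposition~\ref{merge}$(b)$. By (L1), it then follows the image under $g$ of the reference path. Its earlier rounds have dates less than $\alpha<0$, and its later rounds have dates greater than $\beta\ge h$. In between, the signs of the test polynomials show that the same rounds as in the reference path are dated in $[0,h)$. This defines $f_h(x)$.

Finally, as $x\in X^*$, Proposition \ref{merge}$(a)$ provides admissible runs on $x$ which start arbitrarily early. So any two values of $s$ give the same integer. \qed
\end{proof}

\section{Probabilistic Analysis}

We now show that the costs at distant dates are nearly independent. We treat two random lattices $x$ at the same time.
\begin{itemize}
\item In the \emph{stationary case}, $x$ has law $\nu$. We set $S=\infty$ and $J=\Z$.
\item In the \emph{stage case}, $x$ and $T$ are those of Proposition \ref{stage}, with $T$ large. We set $S=T^{1/8}$ and $J=\Z\cap[S^2,T-S^2]$. We condition on values of $\xi_{m+1},\dots,\xi_k$ for which $\hgt(\Lambda)\le e^S$.
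\end{itemize}
All estimates are uniform in $T$ and in the conditioning. The exponent $A$ may always be taken arbitrarily large, with an implied constant that depends on it.

\paragraph{\bf\em Equidistribution.}
The flow $a_t$ is exponentially mixing: for bounded Lipschitz functions $\phi,\psi$ and $t\ge0$,
\begin{equation}\label{mixing}
|\nu(\psi\cdot\phi\circ a_t)-\nu(\psi)\nu(\phi)|\ll e^{-ct}\|\phi\|\,\|\psi\|.
\end{equation}
This is proved in \cite[\S2.4]{KM} with Sobolev norms, and the Lipschitz form follows by convolution.

\begin{proposition}\label{equi}
Let $0\le\gamma\le S^2$, and let $j_1<\dots<j_r$ be elements of $J$ whose gaps are at least $\gamma$. Then
$$\Big|\E\Big[\prod_{i=1}^r\phi_i(a_{j_i}x)\Big]-\prod_{i=1}^r\nu(\phi_i)\Big|\ll_re^{-c\gamma}\prod_{i=1}^r\|\phi_i\|.$$
\end{proposition}

\begin{proof}
We first recall the thickening argument of Margulis (see \cite{KM}), which gives, for every $x'\in X$ and $t\ge0$,
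\begin{equation}\label{horo}
\Big|\int_{[0,1]^k}\phi(a_tu(\zeta)x')\,d\zeta-\nu(\phi)\Big|\ll\hgt(x')^Ce^{-ct}\|\phi\|.
\end{equation}
Let $\rho$ be small. Draw $\zeta$ with a smooth density at $L^1$-distance $O(\rho)$ from the uniform one. Draw $g$ with a smooth density in the $\rho$-neighbourhood of $I$ in the stabilizer of the line $\R e_n$. These densities can be chosen so that $gu(\zeta)$ has a density on ${\rm SL}_n(\R)$ with bounded support and Lipschitz norm $O(\rho^{-C})$. The lattice $x'$ has a basis with $\|B^{\pm1}\|\ll\hgt(x')^C$, so it has $O(\hgt(x')^C)$ automorphisms in a given bounded set. Hence $gu(\zeta)x'$ has a density $\psi$ with $\|\psi\|\ll(\hgt(x')/\rho)^C$. Since $a_tga_{-t}=I+O(\rho)$, the estimate \eqref{mixing} bounds the left side of \eqref{horo} by $O(\rho+e^{-ct}\|\psi\|)\|\phi\|$. Taking for $\rho$ a small power of $e^{-t}$ proves \eqref{horo}.

In the stage case, add to $v$ an independent uniform element of $e^{-T}[0,1)^k$. By \eqref{comm}, this moves each $a_{j_i}x$ by $O(e^{-\gamma})$. So we may assume that $v$ is uniform on the torus $\R^k/\Lambda$. In both cases, the law of $x$ is now invariant under all the maps $u(\zeta)$. We claim that
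\begin{equation}\label{tail}
\PP[\hgt(a_tx)>R]\ll R^{-n}\qquad(R\ge1),
\end{equation}
for all $t$ in the stationary case, and for $t\ge nS$ in the stage case. The former follows from Siegel's mean value theorem. In the latter, the vectors of $a_tx$ are $e^{t/n}(z+yv,e^{-t}y)$, with $z\in\Lambda$ and $y\in\Z$. The nonzero ones with $y=0$ have length at least $1$. A vector shorter than $1/R$ thus requires $0<|y|<e^{kt/n}/R$, with $yv$ within $e^{-t/n}/R$ of $\Lambda$. As $yv$ is uniform on the torus, each $y$ contributes $O(e^{-kt/n}R^{-k})$. This proves \eqref{tail}.

Let $t=j_r-\gamma/2$, which is at least $S^2/2\ge nS$ in the stage case. Replace $x$ by $u(e^{-t}\zeta)x$, with $\zeta$ uniform in $[0,1]^k$. The law is unchanged. The points $a_{j_i}x$ with $i<r$ move by $O(e^{-\gamma/2})$, and the last one becomes $a_{\gamma/2}u(\zeta)a_tx$. By \eqref{horo}, the average over $\zeta$ of the last factor is
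$$\nu(\phi_r)+O\big(\min(1,\hgt(a_tx)^Ce^{-c\gamma})\big)\|\phi_r\|.$$
By \eqref{tail}, the mean of the minimum is exponentially small in $\gamma$. Conclude by induction on $r$. \qed
\end{proof}

\paragraph{\bf\em Cumulants.}
We say that a family of random variables $(Y_j)_{j\in J}$ is \emph{local} if, for each finite $s\in[s_0,S]$, there is a function $\phi_s$ such that
$$\|\phi_s\|\le e^{Cs},\qquad\|Y_j-\phi_s(a_jx)\|_{L^p}\ll_{p}s^{-A}\quad\hbox{for all }j\in J,\ p<\infty.$$
The clustering argument in the next proof is that of \cite{BG}.

\begin{proposition}\label{cum}
$(a)$ For a local family, the joint cumulant of $Y_{j_1},\dots,Y_{j_r}$ is $O_r((1+\Delta)^{-A})$, where $\Delta=\max j_i-\min j_i$. Hence, for a finite interval $J'\subset J$, the $r$-th cumulant of $\sum_{j\in J'}Y_j$ is $O_r(|J'|)$.

$(b)$ The probability that $a_jx\notin\cO'$ for all $j\in J'$ is $O(|J'|^{-A})$.
\end{proposition}

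\begin{proof}
$(a)$ The $Y_j$ are bounded in every $L^p$, so we may assume that $\Delta$ is large. Order the indices. Let $Q$ be a large constant depending on $r$, and let $s^*=\min(\Delta/r,S)$. There are $r-1$ gaps between consecutive indices. So, for one of the $r$ values $s=s^*Q^{-i}$, $1\le i\le r$, no gap lies in $(s,Qs)$. The largest gap is at least $s^*\ge Qs$. The indices thus split into at least two clusters, each of diameter at most $rs$, at mutual distances at least $Qs$.

Replace each $Y_j$ by $\phi_s(a_jx)$. By H\"older's inequality, this changes the cumulant by $O(s^{-A})$. A product of the new variables inside one cluster is a function of norm $e^{O_r(s)}$, evaluated at $a_jx$, where $j$ is the first index of the cluster. Apply Proposition \ref{equi} with $\gamma=Qs\le S$. Up to errors $e^{O_r(s)-cQs}$, all mixed moments are those of a family in which the clusters are independent. The joint cumulant of that family is zero. For large $Q$, our cumulant is therefore $O(s^{-A})$. Finally $s\gg\Delta^{1/8}$, because $\Delta\le T=S^8$ in the stage case.

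$(b)$ Take a Lipschitz function $\chi\ge0$ supported in $\cO'$, with $\nu(\chi)>0$. The family $\chi(a_jx)$ is local. By Proposition \ref{equi} with $r=1$ and $\gamma=S^2$ (or by invariance, in the stationary case), its sum over $J'$ has mean $\gg|J'|$. By $(a)$, its central moment of order $2r$ is $O_r(|J'|^r)$. Apply Markov's inequality. \qed
\end{proof}

By $(b)$, we have $\nu(X\setminus\cR_s)\ll s^{-A}$. So $f_h$ is defined almost everywhere and belongs to every $L^p(\nu)$, $p<\infty$. From now on, let $f=f_1$. In the stage case, let $Y_j$ be the number of swaps of stage $k$ in the rounds dated in $[j,j+1)$.

\begin{proposition}\label{local}
The family $(f(a_jx))$ in the stationary case, and the family $(Y_j)$ in the stage case, are local, with the same functions $\phi_s$.
\end{proposition}

\begin{proof}
Let $\rho=e^{-D's}$. By Proposition \ref{stable}, $f$ takes the same value at any two points of $\cR_s$ at distance at most $\rho$. On the $\rho/4$-neighbourhood $\cR_s^+$ of $\cR_s$, define $\phi_s$ as the value of $f$ at any point of $\cR_s$ within distance $\rho/4$. This function has values in $[0,Cs]$ and Lipschitz constant $O(s/\rho)$. Extend it to $X$ with the same bounds. As $\phi_s=f$ on $\cR_s$, H\"older's inequality settles the stationary case.

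In the stage case, let $j\in J$ and $s\le S$. The map $a_j$ turns the stage into an admissible run on $(a_jx,T-j)$. It starts at a date at most $-j<-s$, and $T-j\ge S^2\ge D's$. By Proposition \ref{stable}, $Y_j=\phi_s(a_jx)$ whenever $a_jx\in\cR_s^+$. Apply Proposition \ref{equi}, with $r=1$ and $\gamma=S^2$, to the function $\min(1,4\dist(\cdot,\cR_s)/\rho)$. This gives
$$\PP[Y_j\ne\phi_s(a_jx)]\le\nu(X\setminus\cR_s)+O(e^{D'S-cS^2})\ll s^{-A}.$$
In particular $\PP[Y_j>Cs]\ll s^{-A}$ for $s\le S$. Moreover $Y_j\ll T=S^8$ by \eqref{worst}. So the $Y_j$ are bounded in every $L^p$, and H\"older's inequality concludes again. \qed
\end{proof}

\paragraph{\bf\em The constants.}
We can now define
\begin{equation}\label{const}
\kappa_k=\int_Xf\,d\nu,\qquad\sigma_k^2=\sum_{j\in\Z}{\rm Cov}_\nu(f,f\circ a_j).
\end{equation}
They depend only on $k$ and $\delta$. By Propositions \ref{cum} and \ref{local}, the terms of the series decay faster than any power of $|j|$.

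\begin{proposition}\label{pos}
The constants $\kappa_k$ and $\sigma_k^2$ are strictly positive.
\end{proposition}

\begin{proof}
By Proposition \ref{stable}, $f_{h+h'}=f_h+f_{h'}\circ a_h$ almost everywhere. As $f_h\ge0$, this gives $\nu(f_h)=\kappa_kh$. For $h>C_1$, Proposition \ref{merge} shows that $f_h\ge1$ almost everywhere on $\cO$. So $\kappa_k>0$.

For integers $h$, the decay of the covariances gives ${\rm Var}_\nu[f_h]=\sigma_k^2h+O(1)$, so $\sigma_k^2\ge0$. Assume $\sigma_k^2=0$. Then $f_h-\kappa_kh$ is bounded in $L^2$ for integers $h$, and by monotonicity for all real $h>0$. Choose $h=1/(2\kappa_k)$. The ergodic sums of $f_h-\frac12$ under $a_h$ are bounded in $L^2$. By Browder's theorem \cite{Br}, a function with this property is a coboundary: $f_h-\frac12=\psi\circ a_h-\psi$, with $\psi\in L^2$ real. As $f_h$ takes integer values, $e^{2\pi i\psi}$ is an eigenfunction of $a_h$ with eigenvalue $-1$. This contradicts mixing. \qed
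\end{proof}

\paragraph{\bf\em Final results for the analysis of the LLL algorithm.}

\begin{theorem}\label{cost}
Fix $1\le m<d$ and $\delta\in(1/4,1)$. With the positive constants \eqref{const}, let
$$\kappa=\sum_{k=m}^{d-1}\frac{\kappa_k}k,\qquad\sigma^2=\sum_{k=m}^{d-1}\frac{\sigma_k^2}k .$$
As $q\to\infty$ through the integers, the number $K$ of swaps of the LLL algorithm on the input \eqref{model} satisfies
$$\E[K]=\kappa\log N+O\big((\log N)^{1/4}\big),\qquad{\rm Var}[K]\sim\sigma^2\log N .$$
Moreover $(K-\kappa\log N)/(\sigma\sqrt{\log N})$ converges to the standard Gaussian law, in distribution and with all its moments.
\end{theorem}

\begin{proof}
Consider first one stage $k$, in the stage case. Use Proposition \ref{local} with $s=S$. Then use Proposition \ref{equi} with $r=1$ and $\gamma=S^2$, for the functions $\phi_S$ and $\phi_S\cdot\phi_S\circ a_i$. For each fixed $i$, and uniformly for $j,j+i\in J$, we obtain
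$$\E[Y_j]=\kappa_k+O(T^{-A}),\qquad{\rm Cov}(Y_j,Y_{j+i})={\rm Cov}_\nu(f,f\circ a_i)+o(1).$$
With Proposition \ref{cum}$(a)$, the sum $\Sigma=\sum_{j\in J}Y_j$ has mean $\kappa_kT+O(T^{1/4})$, variance $(\sigma_k^2+o(1))T$, and higher cumulants $O(T)$. So the moments of $(\Sigma-\kappa_kT)/\sqrt T$ tend to those of a centred Gaussian variable of variance $\sigma_k^2$.

We now bound $K_k-\Sigma$. By Proposition \ref{cum}$(b)$, with probability $1-O(T^{-A})$, there are $\alpha,\beta\in J$ with $\alpha\le2S^2$, $\beta\ge T-2S^2$ and $a_\alpha x,a_\beta x\in\cO$. The swaps not counted in $\Sigma$ then occur before $G(x,\alpha)$ or after $G(x,\beta)$. The initial potential is bounded above by a constant, by (L3) and $\vol\Lambda=1$. So Proposition \ref{merge} and (L2) show that there are $O(S^2)$ such swaps. In all cases $K_k\ll T$. Hence $K_k-\Sigma=O(T^{1/4})$ in every $L^p$.

Let $W_k=(K_k-\frac{\kappa_k}k\log N)/\sqrt{\log N}$. We have shown that, given $\xi_{m+1},\dots,\xi_k$ with $\hgt(\Lambda)\le e^S$, the moments of $W_k$ converge uniformly to those of a centred Gaussian variable of variance $\sigma_k^2/k$. Its conditional mean is $O((\log N)^{-1/4})$. By Proposition \ref{stage}$(b)$, the event $\hgt(\Lambda)>e^S$ has probability $O(Te^{-S})$. It is negligible in all moments, since $K\ll\log N$.

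The variables $W_m,\dots,W_{k-1}$ are functions of $\xi_{m+1},\dots,\xi_k$. By successive conditioning, the joint moments of $W_m,\dots,W_{d-1}$ converge to those of independent Gaussian variables. Summing over $k$ proves the theorem. \qed
\end{proof}

Let $\mathcal B$ be the space of bases of $\R^d$ of determinant $\pm1$, taken up to the signs of their vectors. It is a covering space of $X_d$, and $\nu$ lifts to an invariant measure $\tilde\nu$ on $\mathcal B$.

\begin{theorem}\label{output}
Fix $d\ge2$ and $\delta\in(1/4,1)$. There is an open set $\mathcal F\subset\mathcal B$ of reduced bases, which contains exactly one basis of almost every lattice, with the following property. For every $1\le m<d$, as $q\to\infty$ through the primes, the output of the LLL algorithm on the input \eqref{model}, divided by $N^{1/d}$, belongs to $\mathcal F$ with probability tending to $1$. Its law converges weakly to the restriction of $\tilde\nu$ to $\mathcal F$. Moreover, the mean logarithm of the Hermite factor has a finite limit, independent of $m$:
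$$\E\Big[\log\frac{\|b_1\|}{N^{1/d}}\Big]\longrightarrow\int_{\mathcal F}\log\|b_1\|\,d\tilde\nu .$$
\end{theorem}

\begin{proof}
Take $n=d$. For almost every $x\in X^*$, no basis of $x$ satisfies $|\mu_{ij}|=1/2$ or an equality in \eqref{lovasz}, for the standard norm $\|\cdot\|_0$. For such an $x$, choose $t\le-C_0$ with $a_tx\in\cO$. Let $\Psi(x)\in\mathcal B$ be the output of the run on $(x,0)$ which starts from $G(x,t)$. It does not depend on $t$: by Proposition \ref{merge}, a run which starts early enough passes through the flags of any two choices.

This run involves finitely many strict inequalities. So, for $g$ close to $I$, every admissible run on $(gx,0)$ which starts at a date less than $t$ passes through $G(gx,t)=gG(x,t)$ and ends at $g\Psi(x)$. The local sections $gx\mapsto g\Psi(x)$ agree with $\Psi$ almost everywhere, hence with each other. They extend $\Psi$ to a continuous section of $\mathcal B\to X_d$ over an open set $U$ of full measure. Let $\mathcal F=\Psi(U)$.

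Apply $a_T$ to the last stage, where $T=\frac1{d-1}\log N$. By Proposition \ref{stage}, it becomes an admissible run on $(x_q,0)$, with $x_q=N^{-1/d}L_d$, which starts at a date at most $-T$. Let $U_0\subset U$ be compact. For large $q$, the normalized output is thus $\Psi(x_q)$ whenever $x_q\in U_0$.

We now use the equidistribution of Hecke points (\cite{COU}; see also \cite{GM} for $m=1$). It states that the lattices $q\Z^d\subset L\subset\Z^d$ of index $q^m$, scaled to covolume $1$, become equidistributed for $\nu$ as the prime $q$ tends to infinity. The lattice $L_d$ is uniform in a subset of them of proportion $1-O(1/q)$. So the law of $x_q$ tends to $\nu$. Taking $U_0$ with an interior of measure close to $1$ proves the first two claims.

Finally, $\log(\|b_1\|/N^{1/d})$ is bounded above by \eqref{worst}, and is at least $-\log\hgt(x_q)$. It is therefore uniformly integrable, by Proposition \ref{stage}$(b)$. \qed
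\end{proof}

\paragraph{\bf\em About the constants $\kappa_k$.}
For $k=1$ and $T\to\infty$, the rounds are the steps of the nearest-integer continued fraction, and the date is minus twice the logarithm of the remainder. The classical L\'evy constant of this expansion gives $\kappa_1=(6/\pi^2)\log\frac{1+\sqrt5}2$, which is half the constant of the centred Euclid algorithm. For $k\ge2$, we have no closed form for the integrals in \eqref{const}.

\paragraph{\bf\em Conclusions and Extensions.}
In each fixed dimension, the LLL algorithm obeys the same kind of Gaussian law as Euclid's algorithm. Its output on a typical lattice can also be described without reference to the input basis: go back along the flow until the lattice lies in $\cO$, take its only reduced flag, and run the algorithm from there.

Our estimates are not uniform in $d$. Theorem \ref{output} proves that the limiting mean Hermite factor exists in each dimension, but it does not explain the experimental value $1.02$. That question now concerns the shape of the sets $\mathcal F$ as $d\to\infty$. The growth of $\kappa_k$ with $k$, and the law of the bit complexity, also remain to be determined.

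\end{document}
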